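# A Complete Downscale Double Cascade in Thermally Forced Two-layer Quasi-geostrophic Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations suggest that the two-layer quasi-geostrophic model can carry energy and potential enstrophy downscale through one inertial range. The existing rigorous results constrain these fluxes without showing that they are present. We prove that the double cascade occurs in the hyperviscous model with nondegenerate white thermal forcing, when the deformation wavenumber $k_R$ is large and the asymmetric part of the Ekman damping is weak. In every stationary state, asymptotically all of the injected energy and potential enstrophy go downscale. If the forcing amplitudes are bounded below by a power law, the inertial range extends to a positive power of $k_R$, and the viscosity may vanish as a power of $1/k_R$. We assume nothing about spectra, locality or anomalous dissipation. The cascade is sustained by baroclinic instability, without external stirring.

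## 1. Introduction

Very little energy can reach small scales in two-dimensional turbulence. If energy and enstrophy are injected at rates $\varepsilon$ and $k_f^2\varepsilon$, the energy flux through the wavenumber $k$ is at most $\varepsilon k_f^2/k^2$. Tung and Orlando [2] nevertheless found coexisting downscale fluxes of both invariants in a simulation of the two-layer model, and proposed this double cascade as the origin of the Nastrom–Gage spectrum. Their interpretation was disputed by Smith [3].

Gkioulekas and Tung [1,4] proved that the net energy flux is upscale in two dimensions, and examined which dissipation terms might free the two-layer model from the two-dimensional flux constraints. Gkioulekas [5] then showed that thermal forcing at large scales injects the two invariants in the ratio $k_R^2$. This puts the transition wavenumber of the Tung–Orlando theory near $k_R$, *provided* that what is injected does cascade downscale. Further constraints were obtained in [6,7], but the proviso remained unproved. The downscale transfer of baroclinic energy in the theory of Salmon [8] likewise rests on triad arguments, closures and simulations.

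Exact flux laws are known for the stochastic Navier–Stokes [9], $\beta$-plane [10], surface quasi-geostrophic [11] and Charney–Hasegawa–Mima [12] equations. They assume weak anomalous dissipation, which says in effect that the cascading invariant is not dissipated near the forcing scale. Bedrossian, Blumenthal and Punshon-Smith [13] proved this property for a passive scalar in a randomly stirred flow. Their setting differs from the thermally forced two-layer model, where the temperature has to generate the flow that mixes it.

Here we prove the double cascade for that model in the limit $k_R\to\infty$. To our knowledge it is the first proof that this model carries the injected energy to arbitrarily small scales. The argument opposes two facts. The conservation laws make the barotropic flow weak, so a temperature field of order one would have to evolve slowly. But every such field is baroclinically unstable, and the noise does not let it evolve slowly. Hence the large-scale temperature is small, and so is the large-scale dissipation.

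Three ideas are borrowed. Bedrossian and Liss [14] used the instability of undamped equilibria to obtain energy transfer in finite-dimensional systems. That noise along an unstable direction prevents trapping is the principle of [15,16]. Our construction of the growing mode follows the variational method of Guo and Tice [17].

Section 2 sets up the model and states the theorem. Sections 3 and 4 establish the two opposing facts, and section 5 combines them. The limitations of the result are discussed in section 6.

## 2. Dynamics of the Two-layer Model

All fields are real, $2\pi$-periodic in $x$ and $y$, and have zero mean. We write $\langle f,g\rangle$ for the spatial average of $fg$, and $\mathbb E$ for the ensemble average. Let $\Lambda=-\nabla^2$, $\|f\|_s=\|\Lambda^{s/2}f\|$ and $\|f\|=\|f\|_0$. The field $f^{<k}$ retains the wavevectors with $|\mathbf p|\le k$, and $f^{>k}=f-f^{<k}$. With $J(a,b)=a_xb_y-a_yb_x$, the form $\langle a,J(b,c)\rangle$ is totally antisymmetric.

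### 2.1 Governing Equations

The potential vorticities $q_{1,2}=\nabla^2\psi_{1,2}\pm\frac12k_R^2(\psi_2-\psi_1)$ satisfy

$$
\begin{aligned}
\partial_tq_1+J(\psi_1,q_1)&=D\Lambda\psi_1-k_R\dot W,\\
\partial_tq_2+J(\psi_2,q_2)&=(D+\nu_E)\Lambda\psi_2+k_R\dot W.
\end{aligned}\tag{1}
$$

The operator $D$ has a real even symbol $d$ with

$$
\nu|\mathbf p|^{2\kappa}\le d(\mathbf p)\le d_*|\mathbf p|^{2\kappa},\qquad 0<\nu\le1,
$$

for an integer $\kappa\ge3$. Besides hyperviscosity, it may contain molecular viscosity and Ekman damping of any fixed strength acting on both layers. The coefficient $\nu_E$ is the additional drag on the lower layer.

The thermal forcing is $W=\sum_jb_je_jw_j(t)$. Here the $e_j$ are the orthonormal sines and cosines, with wavenumbers $k_j$, and the $w_j$ are independent Brownian motions. Define

$$
\varepsilon=\tfrac12\sum_jb_j^2\in(0,\infty),\qquad \varepsilon(k)=\tfrac12\sum_{k_j\le k}b_j^2,\qquad b_*(L)=\min_{k_j\le L}|b_j|.
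$$

Let $\psi=(\psi_1+\psi_2)/2$ and $\tau=(\psi_1-\psi_2)/2$, so that $\tau$ is proportional to the temperature. We abbreviate

$$
n=\kappa+1,\qquad \delta=k_R^{-2},\qquad r=\nu_E/2,\qquad M=1+\delta\Lambda,
$$

and $S(a,b)=J(a,\Lambda b)+J(b,\Lambda a)$. The sum and the difference of the equations (1) give

$$
\partial_t\Lambda\psi+\tfrac12S(\psi,\psi)+\tfrac12S(\tau,\tau)=-D\Lambda\psi-r\Lambda(\psi-\tau),\tag{2}
$$

$$
\partial_tM\tau+J(\psi,\tau)+\delta S(\psi,\tau)=-\delta D\Lambda\tau+\delta r\Lambda(\psi-\tau)+k_R^{-1}\dot W.\tag{3}
$$

Since $n\ge4$, the Sobolev product rule yields

$$
\begin{gathered}
\|J(a,b)\|_s\le C\|a\|_n\|b\|_{s+1}\qquad(0\le s\le n-1),\\
\|S(a,b)\|_{n-3}\le C\|a\|_n\|b\|_n,\qquad \|S(a,b)\|\le C\|a\|_n\|b\|_3 .
\end{gathered}\tag{4}
$$

We also have $|\mathbf p\times\mathbf q|\le|\mathbf p+\mathbf q|\min(|\mathbf p|,|\mathbf q|)$, and therefore

$$
|\mathbf p\times\mathbf q|\,\big||\mathbf p|^2-|\mathbf q|^2\big|\le2|\mathbf p+\mathbf q|^2|\mathbf p||\mathbf q|.\tag{5}
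$$

The left side is the modulus of the symbol of $S$. Using $\sum_{\mathbf p}|\mathbf p|^2|\hat\phi(\mathbf p)|\le C\|\phi\|_4$ and duality, we obtain

$$
\|S(a,b)\|_{-n}\le C\|a\|_1\|b\|_1.\tag{6}
$$

### 2.2 Conservation Laws

The nonlinear terms conserve the energy and the potential enstrophy,

$$
E=\tfrac12\big(\|\psi\|_1^2+\|\tau\|_1^2+k_R^2\|\tau\|^2\big),\qquad G=\tfrac14\big(\|q_1\|^2+\|q_2\|^2\big).
$$

By (6), the nonlinearity is a bounded bilinear map from $H^1$ to $H^{-n}$. The standard theory of the stochastic Navier–Stokes equations [18, Ch. 2] therefore gives global well-posedness in $H^1\times H^1$, Itô's formula, and the existence of invariant measures. A *stationary solution* is one whose initial state is independent of $W$ and is distributed according to an invariant measure. We do not need this measure to be unique.

From now on we assume

$$
k_R\ge1,\qquad 0\le\nu_E\le\mu,\qquad\text{where }\ \mu\equiv k_R^{-3/5}.\tag{7}
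$$

Constants $C$ depend only on $\kappa,d_*,\varepsilon$. We write $A\lesssim B$, or $A=O(B)$, when $|A|\le C\nu^{-C}B$.

The energy budget reads

$$
dE=\Big[\tfrac12\sum_j\frac{b_j^2}{1+\delta k_j^2}-\mathcal D(\psi,\tau)\Big]dt+k_R\langle\tau,dW\rangle,
$$

where $\mathcal D(\psi,\tau)=\langle D\Lambda\psi,\psi\rangle+\langle D\Lambda\tau,\tau\rangle+r\|\psi-\tau\|_1^2$.

Put $X=\delta E$. Then $\|\tau\|^2\le2X$ and $\mathcal D\ge\nu X$, and the quadratic variation of $X$ grows at a rate at most $4\delta\varepsilon X$. Itô's formula, with the usual localization, gives $\nu\,\mathbb EX^m\le(2m-1)\varepsilon\,\mathbb EX^{m-1}$ for stationary solutions. Thus, uniformly in $k_R$,

$$
\mathbb E\big(\|\psi\|_n^2+\|\tau\|_n^2\big)\le\varepsilon/\nu,\qquad \mathbb E\|\tau\|^m\lesssim1\quad\text{for each fixed }m.\tag{8}
$$

All moments of $E$ are finite, so the cubic terms averaged below are integrable.

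### 2.3 Direction of the Fluxes

Let $\Pi_E(k)$ and $\Pi_G(k)$ be the mean rates at which the nonlinear terms remove $E$ and $G$ from the wavenumbers up to $k$. Stationarity gives

$$
\Pi_E(k)=\tfrac12\sum_{k_j\le k}\frac{b_j^2}{1+\delta k_j^2}-\mathbb E\,\mathcal D(\psi^{<k},\tau^{<k}),\tag{9}
$$

$$
k_R^{-2}\Pi_G(k)=\varepsilon(k)-\mathbb E\,\mathcal D'(\psi^{<k},\tau^{<k}),\tag{10}
$$

with

$$
\mathcal D'(\psi,\tau)=\delta\langle D\Lambda^2\psi,\psi\rangle+\langle DM\Lambda\tau,\tau\rangle+r\langle\Lambda(\psi-\tau),\delta\Lambda\psi-M\tau\rangle .
$$

The deviation from a complete double cascade is measured by

$$
\Delta(k)=|\Pi_E(k)-\varepsilon(k)|+|k_R^{-2}\Pi_G(k)-\varepsilon(k)|.
$$

For $1\le k\le k_R$, equations (9) and (10) imply

$$
\Delta(k)\le Ck^{2n}\big(\delta+\mathbb E\|\psi\|^2+\mathbb E\|\tau\|^2\big).\tag{11}
$$

If the nonlinear terms were absent, both fluxes would vanish and $\mathbb E\|\tau\|^2$ would stay of order one. The nonlinear model behaves in the opposite way.

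**Theorem.** *Let $\kappa\ge3$ and assume (7). There is a constant $C=C(\kappa,d_*,\varepsilon)$ such that every stationary solution satisfies*

$$
\Delta(k)\le Ck^{2\kappa+2}\left[\frac{\nu^{-C}}{R}+k_R^{-1/25}\Big(\frac{Q}{b_*(Q)}\Big)^{1/2}\right],\qquad Q=C(R/\nu)^C,\tag{12}
$$

*for all $1\le k\le k_R$ and $R\ge1$. For a fixed forcing, the following statements hold uniformly over stationary solutions.*

*(a) If every $b_j\ne0$, then for fixed $\nu$ and $k$,*

$$
\Pi_E(k)\to\varepsilon(k),\qquad k_R^{-2}\Pi_G(k)\to\varepsilon(k)\qquad\text{as }k_R\to\infty .
$$

*(b) If $|b_j|\ge b_0k_j^{-s}$ for some $b_0,s>0$, then there are $c,C'>0$ such that*

$$
\Delta(k)\le C'k_R^{-c}\qquad\text{whenever }\ 1\le k\le k_R^{c}\ \text{ and }\ k_R^{-c}\le\nu\le1 .
$$

*(c) For fixed $\nu$, we have $\Pi_E(k)\to0$ when $k_R\to\infty$ and $k/k_R^{2/5}\to\infty$.*

Beyond the main forcing range $\varepsilon(k)$ approaches $\varepsilon$. Under (b), therefore, $\Pi_E=\varepsilon+o(1)$ and $\Pi_G=k_R^2(\varepsilon+o(1))$ throughout $1\ll k\le k_R^c$. Under (a), the integral $\int_0^kq\,\Pi_E(q)\,dq$ has a positive limit for every $k>1$. In two dimensions the same integral is negative beyond the forcing range [1].

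The tail of the forcing may be as weak as we please. By (12), a prescribed accuracy on a prescribed range of $k$ requires only finitely many nonzero $b_j$. Some nondegeneracy is necessary, however. If a single wavenumber shell is forced and $\nu_E=0$, there is a stationary solution with $\psi=0$, with $\tau$ Gaussian on that shell, and with no flux at all.

## 3. The Weakness of the Barotropic Flow

Let $\gamma^2=\mathbb E\|\psi\|_n^2$. We claim that every stationary solution satisfies

$$
\gamma\lesssim\mu .\tag{13}
$$

### 3.1 Comparison of Two Budgets

The barotropic energy budget of (2), together with (8), gives

$$
\mathbb E\langle D\Lambda\psi,\psi\rangle=-\mathbb E\langle\Lambda\tau,J(\psi,\tau)\rangle+O(r\gamma).\tag{14}
$$

The conversion term on the right is also the production of temperature gradients. To exploit this, let $\Lambda_N$ have the symbol $\min(|\mathbf p|^2,N^2)$, with $N\ge1$. Itô's formula for $\frac12\langle\Lambda_N\tau,M\tau\rangle$ yields

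$$
\begin{aligned}
-\mathbb E\langle\Lambda_N\tau,J(\psi,\tau)\rangle={}&\delta\,\mathbb E\langle\Lambda_N\tau,D\Lambda\tau\rangle-\delta I_N\\
&+\delta\,\mathbb E\langle\Lambda_N\tau,S(\psi,\tau)-r\Lambda(\psi-\tau)\rangle,
\end{aligned}\tag{15}
$$

where

$$
I_N=\tfrac12\sum_j\frac{b_j^2\min(k_j^2,N^2)}{1+\delta k_j^2}.
$$

Interpolation gives $\|\tau\|^2\|\tau\|_3^2\le\|\tau\|^{5/2}\|\tau\|_4^{3/2}$, whose mean is $O(1)$ by (8) and Hölder's inequality. By (4), the last term of (15) is then $O(\delta N^2(\gamma+r))$.

The conversion terms in (14) and (15) differ by

$$
T=\langle\psi,J(\tau,(\Lambda-\Lambda_N)\tau)\rangle .
$$

Write $T$ as a Fourier sum and symmetrize in the wavevectors $\mathbf p,\mathbf q$ of the two factors $\tau$. The coefficient has modulus $\frac12|\mathbf p\times\mathbf q|\,|\chi(\mathbf p)-\chi(\mathbf q)|$, where $\chi(\mathbf p)=(|\mathbf p|^2-N^2)_+$. It is bounded by (5), and it vanishes unless one of $|\mathbf p|,|\mathbf q|$ exceeds $N$. Consequently

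$$
\begin{aligned}
|T|&\le C\|\psi\|_n\|\tau\|_1\|\tau^{>N}\|_1\le CN^{-3/2}\|\psi\|_n\|\tau\|_1\|\tau\|_{5/2}\\
&\le CN^{-3/2}\|\psi\|_n\|\tau\|^{9/8}\|\tau\|_4^{7/8}.
\end{aligned}
$$

Since $7/8<1$, Hölder's inequality and (8) give $\mathbb E|T|\lesssim N^{-3/2}\gamma$. We arrive at

$$
\begin{aligned}
\mathbb E\langle D\Lambda\psi,\psi\rangle={}&\delta\,\mathbb E\langle\Lambda_N\tau,D\Lambda\tau\rangle-\delta I_N\\
&+O\big((N^{-3/2}+r)\gamma+\delta N^2(\gamma+r)\big).
\end{aligned}\tag{16}
$$

The first term on the right is at most $\delta N^2\varepsilon$, and $\gamma+r\lesssim1$. Choose $N=k_R^{2/5}$, so that $\delta N^2=\mu^2$ and $N^{-3/2}=\mu$. Then $\gamma^2\lesssim\mu^2+\mu\gamma$, which proves (13).

### 3.2 The End of the Cascade

Now take $N=k\ge k_R^{2/5}$ in (16), divide by $\delta k^2$, and use (13). This gives

$$
\mathbb E\langle D\Lambda\tau^{>k},\tau^{>k}\rangle\le k^{-2}I_k+O\big(k_R^{4/5}k^{-2}+\mu\big).
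$$

The other terms of $\mathbb E\,\mathcal D(\psi^{>k},\tau^{>k})$ are $O(\mu)$. By (9) and the total energy budget, $\Pi_E(k)$ is this dissipation minus the energy input above $k$. That input and $k^{-2}I_k$ both tend to zero as $k\to\infty$, uniformly in $k_R$, by dominated convergence. This proves part (c).

## 4. Baroclinic Instability of an Arbitrary Temperature Field

Fix $R\ge1$ and a field $a$ with

$$
\|a\|\ge1/R,\qquad\|a\|_n\le R.\tag{17}
$$

In this section and the next, $A\lesssim_RB$ means $|A|\le C(R/\nu)^CB$.

### 4.1 The Energy Principle

For $\phi,\xi\in H^n$, define

$$
g_\phi=\Lambda J(\phi,a)-J(\phi,\Lambda a),\qquad h(\phi,\xi)=\langle g_\phi,J(\xi,a)\rangle .
$$

Integration by parts gives

$$
\langle\phi,S(a,\theta)\rangle=\langle g_\phi,\theta\rangle\tag{18}
$$

for any field $\theta$. A displacement with streamfunction $\xi$ changes $a$ by $-J(\xi,a)$, and $h$ describes the resulting force on the barotropic flow. It is the counterpart of the energy principle of ideal magnetohydrodynamics [19], with the sign reversed. From (4),

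$$
\|g_\phi\|_{n-3}\le CR\|\phi\|_n,\qquad |h(\phi,\xi)|\le CR^2\|\phi\|_n\|\xi\|_1.\tag{19}
$$

Let $F=J(a,\Lambda a)$. The Jacobi identity shows that $h$ is symmetric up to a term proportional to $F$:

$$
\begin{aligned}
h(\phi,\xi)-h(\xi,\phi)&=\langle\Lambda a,J(\phi,J(\xi,a))-J(\xi,J(\phi,a))\rangle\\
&=\langle\Lambda a,J(J(\phi,\xi),a)\rangle=\langle J(\phi,\xi),F\rangle .
\end{aligned}\tag{20}
$$

The essential point is that $h$ always has a positive direction. If $\phi$ depends only on $x$, then

$$
h(\phi,\phi)=\|\nabla(\phi'a_y)\|^2-\langle\phi'a_y,\phi'\Lambda a_y\rangle .
$$

Sum this over $\phi=\sqrt2\cos x$ and $\phi=\sqrt2\sin x$, using $\sum\phi'^2=\sum\phi''^2=2$ and $\sum\phi'\phi''=0$. The terms $2\|\nabla a_y\|^2$ cancel, and $2\|a_y\|^2$ remains. Adding the corresponding modes in $y$, we obtain the exact identity

$$
\sum_{k_j=1}h(e_j,e_j)=2\|a\|_1^2.\tag{21}
$$

### 4.2 The Growing Mode

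We claim that there are $\sigma>0$, $L\ge1$ and $\phi\in H^n$, with $\|\phi\|_n=1$, such that

$$
\sigma\langle(\sigma+D)\Lambda\phi,\xi\rangle=h(\phi,\xi)-\tfrac12\langle J(\phi,\xi),F\rangle\qquad\text{for all }\xi\in H^n,\tag{22}
$$

and such that $g=g_\phi$ satisfies

$$
\sigma+\sigma^{-1}+L+\|g^{<L}\|^{-1}\lesssim_R1.\tag{23}
$$

To see this, consider for $\sigma>0$ the quotient

$$
\Gamma(\sigma)=\sup_{\phi\ne0}\frac{h(\phi,\phi)}{\sigma\langle(\sigma+D)\Lambda\phi,\phi\rangle}.
$$

By (21) and (19),

$$
\frac{1}{2R^2\sigma(\sigma+d_*)}\le\Gamma(\sigma)\le\frac{CR^2}{\nu\sigma}.
$$

Increasing $\sigma$ to $\sigma'$ multiplies the denominator by a factor between $1$ and $(\sigma'/\sigma)^2$, so $\Gamma$ is continuous. Hence $\Gamma(\sigma)=1$ for some $\sigma$ with

$$
(CR^2)^{-1}\le\sigma\le CR^2/\nu .
$$

The denominator is equivalent to $\|\phi\|_n^2$. The numerator is weakly continuous, by (19) and the compactness of $H^n\subset H^1$. The supremum is therefore attained, and we normalize the maximizer by $\|\phi\|_n=1$. In view of (20), its Euler–Lagrange equation is (22).

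Finally, $\nu\sigma\le h(\phi,\phi)\le CR\|g\|$, whereas $\|g^{>L}\|\le\|g\|_1/L\le CR/L$. Taking $L=CR^4/\nu$ with $C$ large gives $\|g^{<L}\|\ge\nu/(CR^3)$. This proves (23).

## 5. The Double Cascade

Consider a stationary solution, and put $a=\tau(0)$ and $\theta(t)=\tau(t)-a$. Let $\mathcal A$ be the event on which

$$
\|a\|_n\le R,\qquad\|\psi(0)\|_n+\|\psi(1)\|_n\le R\mu,
$$

and, for all $t\ge0$,

$$
\int_0^t\big(\|\tau\|_n^2+\mu^{-2}\|\psi\|_n^2\big)\,ds+\|W(t)\|^2\le R^2(1+t)^2.
$$

By (8), (13) and stationarity, the integral of $(1+t)^{-2}(\|\tau\|_n^2+\mu^{-2}\|\psi\|_n^2)$ over $(0,\infty)$ has mean $O(1)$. So does $\sup_t(1+t)^{-2}\|W(t)\|^2$, by Doob's inequality on dyadic intervals. Markov's inequality gives

$$
\mathbb P(\mathcal A^c)\lesssim R^{-2}.\tag{24}
$$

We now show that $\mathcal A$ and $\|a\|\ge1/R$ are unlikely to occur together.

### 5.1 Slow Evolution of the Temperature

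Take $N=k_R^{1/n}$, so that

$$
N^{1-n}=\delta N^{n+1}=k_R^{-1}N=k_R^{-1+1/n}\le\mu .
$$

Integrate (3) in time and use $M\ge1$ and (4). On $\mathcal A$ this gives

$$
\begin{aligned}
\|\theta^{<N}(t)\|_1\le{}&C\int_0^t\Big[\|\psi\|_n\|\tau\|_n+\delta N^{n+1}\big(\|\tau\|_n+\|\psi\|_n\big)\Big]ds\\
&+k_R^{-1}N\|W(t)\|\ \lesssim_R\ \mu(1+t)^2.
\end{aligned}
$$

For the remaining modes, $\|\theta^{>N}(t)\|_1\le N^{1-n}(\|\tau(t)\|_n+R)$. Hence

$$
\int_0^t\|\theta\|_1^2\,ds\lesssim_R\mu^2(1+t)^5.\tag{25}
$$

It follows that $a$ is nearly steady. Indeed,

$$
\tfrac12S(\tau,\tau)=F+S(a,\theta)+\tfrac12S(\theta,\theta).\tag{26}
$$

Integrating (2) over $0\le t\le1$, and using (6), (25) and $r\le\mu$, we find $\|F\|_{-n}\lesssim_R\mu$. Also $\|F\|_{n-3}\le CR^2$ by (4). Interpolation, with weight $1/(2n-3)\le1/5$ on the latter norm, gives

$$
\|F\|_{1-n}\lesssim_R\mu^{4/5}.\tag{27}
$$

### 5.2 The Growing Mode and the Noise

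Fix an initial state satisfying (17), and take $\sigma,\phi,g,L$ from section 4.2. These depend on the initial state alone. Write

$$
\bar f=\int_0^\infty e^{-\sigma t}f(t)\,dt,\qquad Z=\sigma\bar W=\int_0^\infty e^{-\sigma t}\,dW .
$$

On $\mathcal A$, the time integrals of all terms of (2) and (3) grow at most polynomially in $H^{-n}$. Both equations may therefore be Laplace transformed. Polynomial growth costs only powers of $1/\sigma$, which (23) controls. In particular,

$$
\|\bar\psi\|_n\lesssim_R\mu,\qquad\|\bar\theta\|_1\lesssim_R\mu,\qquad\|\bar\tau\|_n+\|\bar\theta\|_n+\|Z\|\lesssim_R1.
$$

We begin with the temperature equation. Define

$$
\rho=\sigma\bar\theta+J(\bar\psi,a)-k_R^{-1}Z.\tag{28}
$$

The transform of (3) says that

$$
\rho=-\overline{J(\psi,\theta)}-\delta\Big[\sigma\Lambda\bar\theta+\overline{S(\psi,\tau)}+D\Lambda\bar\tau-r\Lambda(\bar\psi-\bar\tau)\Big].\tag{29}
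$$

We estimate the low modes of $\rho$ from (29), using (4) and (25), and the high modes from (28):

$$
\begin{aligned}
\|\rho^{<N}\|_{3-n}&\lesssim_R\mu^2+\delta N^3,\\
\|\rho^{>N}\|_{3-n}&\lesssim_RN^{3-2n}+\mu N^{4-2n}+k_R^{-1}N^{3-n}.
\end{aligned}
$$

Because $n\ge4$, each term containing $N$ is at most $k_R^{-5/4}\le\mu^2$. With (19), we conclude that

$$
|\langle g,\rho\rangle|\lesssim_R\mu^2.\tag{30}
$$

Next, transform (2), pair it with $\sigma\phi$, and use (26) and (18). The result is

$$
\begin{aligned}
&\sigma\langle(\sigma+D)\Lambda\phi,\bar\psi\rangle+\sigma\langle g,\bar\theta\rangle-Y\\
&\qquad=-\frac\sigma2\big\langle\phi,\overline{S(\psi,\psi)}+\overline{S(\theta,\theta)}\big\rangle-\sigma r\langle\Lambda\phi,\bar\psi-\bar\theta\rangle,
\end{aligned}\tag{31}
$$

where

$$
Y=\langle\phi,\sigma\Lambda\psi(0)-F+r\Lambda a\rangle
$$

is determined by the initial state. By (6), (25) and $r\le\mu$, the right side of (31) is $\lesssim_R\mu^2$.

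Apply (22) with $\xi=\bar\psi$ to the first term of (31), and (28) to the second. The two contributions $\pm h(\phi,\bar\psi)$ cancel, and the left side of (31) becomes

$$
k_R^{-1}\langle g,Z\rangle-Y+\langle g,\rho\rangle-\tfrac12\langle J(\phi,\bar\psi),F\rangle .
$$

By (4) and (27),

$$
|\langle J(\phi,\bar\psi),F\rangle|\le\|J(\phi,\bar\psi)\|_{n-1}\|F\|_{1-n}\lesssim_R\mu^{9/5}.
$$

Now $\mu^{9/5}=k_R^{-27/25}$ is smaller than the noise amplitude $k_R^{-1}$. Together with (30), we have shown that on $\mathcal A$

$$
|\langle g,Z\rangle-k_RY|\lesssim_Rk_R^{-2/25}.\tag{32}
$$

In other words, the solution can evolve slowly only if the future noise almost exactly cancels a number fixed at time zero.

For the given initial state, $\langle g,Z\rangle$ is Gaussian with variance

$$
\frac1{2\sigma}\sum_jb_j^2\langle g,e_j\rangle^2\ge\frac{b_*(L)^2\|g^{<L}\|^2}{2\sigma}.
$$

By (23), the probability of (32) is $\lesssim_Rk_R^{-2/25}/b_*(L)$. This bounds the conditional probability of $\mathcal A$ for each initial state satisfying (17), so no measurable choice of $\phi$ is needed. Integrating over the initial state and adding (24), we obtain

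$$
\mathbb P\big(\|\tau\|\ge1/R\big)\le C\nu^{-C}R^{-2}+\frac{Q\,k_R^{-2/25}}{b_*(Q)},\qquad Q=C(R/\nu)^C.\tag{33}
$$

### 5.3 The Fluxes

The Cauchy–Schwarz inequality gives

$$
\mathbb E\|\tau\|^2\le R^{-2}+\big(\mathbb E\|\tau\|^4\big)^{1/2}\,\mathbb P\big(\|\tau\|\ge1/R\big)^{1/2}.
$$

Insert (8) and (33), and substitute into (11). The remaining terms $\delta+\mathbb E\|\psi\|^2$ are $O(k_R^{-6/5})$ by (13). Since $b_*\le\sqrt{2\varepsilon}$, they are absorbed by enlarging $C$. This proves (12).

For part (a), let $k_R\to\infty$ in (12), and then let $R\to\infty$.

For part (b), we have $Q/b_*(Q)\le Q^{1+s}/b_0$. Choose $R=k_R^{c_1}$ with $c_1=1/(50C(1+s))$. For $\nu\ge k_R^{-c_1}$ we then have $Q^{1+s}\le C^{1+s}k_R^{1/25}$. The bracket in (12) is thus at most a constant times $\nu^{-C}k_R^{-c_1}+k_R^{-1/50}$. Any sufficiently small $c\le c_1$ gives the stated bound.

Part (c) was proved in section 3.2, so the theorem is established. ∎

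## 6. Conclusions

The thermally forced two-layer model supports a downscale double cascade, and in the regime studied here every stationary state has one. The fraction of the injected energy that crosses a wavenumber $k\gg k_f$ tends to one, whereas in two-dimensional turbulence it is at most $k_f^2/k^2$. The ratio of the two fluxes gives $\sqrt{\Pi_G/\Pi_E}=k_R(1+o(1))$ in the inertial range. The conditional prediction of [5] is thereby made unconditional in this regime. Asymmetric dissipation is not needed for the double cascade itself.

The theorem does not explain the mesoscale part of the Nastrom–Gage spectrum. The cascade runs at wavenumbers below $k_R$, and by part (c) dissipation ends it well before the transition wavenumber. The Danilov inequality $k^2\Pi_E<\Pi_G$ of [1,4] holds throughout the inertial range, and we make no claim about spectral slopes.

The limit $\nu\to0$ at fixed $k_R$ is not covered. There, Salmon's theory [8] predicts that much of the energy reaches the deformation scale and returns upscale in barotropic form. The exponent $c$ is small and has not been optimized. Molecular viscosity alone, a fixed drag on the lower layer alone, and forcing confined strictly to one narrow band also lie outside the proof. The instability identity (21) holds regardless of the forcing and the dissipation, so it remains available in those cases.
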